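\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\RHom}{R\mathcal{H}om}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
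\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

\title{The GW/PT correspondence modulo rational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on every smooth projective threefold, the virtual classes of stable maps and of stable pairs satisfy the Gromov-Witten (GW) / Pandharipande-Thomas (PT) correspondence in the Chow group of the Chow variety of curves. Descendents of zero-cycles and of smooth free rational curves may be inserted. In particular we obtain:
\begin{enumerate}
\item[(i)] for all threefolds, the primary case of a Chow-theoretic correspondence asked for by Oberdieck, and
\item[(ii)] for all Fano threefolds, the correspondence modulo rational equivalence for all descendents of cycles of codimension at least two.
\end{enumerate}
The proof presents the threefold as a finite cover of $\p^3$ and deforms the cover near the curves to be counted.
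\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
The GW/PT correspondence \cite{MNOP,PT,PP1} predicts that stable maps and stable pairs give equivalent counts of curves on a smooth projective threefold $X$. For Fano complete intersections it was proven by Pandharipande and Pixton \cite{PP2} for even insertions, and by Oberdieck \cite{Ob} for all insertions. These are identities between numbers. Oberdieck asked whether they come from identities between algebraic cycles, modulo rational equivalence, on the powers $X^r$ or even on $\Chow_\beta(X)\times X^r$ \cite[Sec.~5.8]{Ob}. This does not follow formally from the numerical statement. Already for a cubic threefold the Chow groups of $X^r$ do not inject into cohomology.

We prove the correspondence modulo rational equivalence with no hypothesis on $X$. The result covers all primary insertions and a class of descendents.

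\subsection{Pandharipande-Thomas classes}
Let $\beta\in H_2(X,\BZ)$, put $d=\int_\beta c_1(T_X)$, and let $\Chow_\beta(X)$ be the variety of effective $1$-cycles of class $\beta$. Let $P_{n,\beta}(X)$ be the moduli space of stable pairs \cite{PT}, with universal sheaf $\BF$. We write $\pi$ for the map which sends a stable pair, or a stable map, to its cycle. A class $\gamma\in A^*(X)$ defines an operator on $A_*(P_{n,\beta}(X))$ by
\[ \tau_k(\gamma)(a)=\mathrm{pr}_{1*}\big(\ch_{2+k}(\BF)\cap(a\times\gamma)\big). \]
For a monomial $\D=\prod_{j=1}^s\tau_{k_j}(\gamma_j)$ we set
\[ \PT^X_\beta(\D)=(-q)^{-d/2}\sum_n q^n\,\pi_*\big(\D\,[P_{n,\beta}(X)]^{\vir}\big). \]

\subsection{Gromov-Witten classes}
Let $\Mbar^\bullet_{g,s,\beta}(X)$ be the moduli space of $s$-marked stable maps whose domain may be disconnected but has no contracted connected component. We set
\[ \GW^X_\beta(\D)=(-iu)^{d}\sum_g u^{2g-2}\,\pi_*\Big(\prod_{j}\psi_j^{k_j}\ev_j^*(\gamma_j)\cap[\Mbar^\bullet_{g,s,\beta}(X)]^{\vir}\Big). \]
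Both series have coefficients in $A_*(\Chow_\beta(X))$.

\subsection{GW/PT correspondence}
Let $\BK$ be the field of rational functions in $(-q)^{1/2}$ over $\BC$. Its elements can be expanded at $q=0$. After setting $(-q)^{1/2}=e^{iu/2}$ they can also be expanded at $u=0$.

\begin{defn}
A series in $q$ and a series in $u$, with coefficients in a vector space $A$, \emph{correspond} if they are the two expansions of one element of $A\otimes\BK$.
\end{defn}

Rationality is thus part of the definition. Let $\widetilde{\mathsf K}_{\alpha,\widehat\alpha}$ be the correspondence matrix of \cite{PP1}, evaluated on the Chern classes of $X$. If all $\gamma_j$ have codimension at least two, their pairwise products vanish, and the transformation of \cite{PP1} reads
\begin{equation}\label{bar}
\overline{\D}=\prod_{j}\ \sum_{\widehat\alpha}\tau_{\widehat\alpha_1-1}\cdots\tau_{\widehat\alpha_\ell-1}\Big(\Delta_*\big(\widetilde{\mathsf K}_{(k_j+1),\widehat\alpha}\cdot\gamma_j\big)\Big).
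\end{equation}
Here $\ell=\ell(\widehat\alpha)$ and $\Delta:X\to X^\ell$ is the small diagonal. The main result is:

\begin{thm}\label{thm:main}
Let $X$ be any smooth projective threefold and $\beta$ any curve class. Let $\gamma_1,\dots,\gamma_s$, with $s\geq0$, lie in the subspace of $A^*(X)$ spanned by points and by smooth free rational curves. Then for $\D=\prod_j\tau_{k_j}(\gamma_j)$ the series $\PT^X_\beta(\D)$ and $\GW^X_\beta(\overline\D)$ correspond in $A_*(\Chow_\beta(X))$.
\end{thm}

The case $s=0$ already determines all primary insertions. Let $\BF_i$ be the pullback of $\BF$ to $P_{n,\beta}(X)\times X^r$ along the $i$-th factor.

\begin{cor}\label{cor:primary}
For all $X$, $\beta$ and $r$, the series
\begin{gather*}
(-q)^{-d/2}\sum_n q^n(\pi\times\mathrm{id})_*\Big(\prod_{i=1}^r\ch_2(\BF_i)\cap\big([P_{n,\beta}(X)]^{\vir}\times[X^r]\big)\Big),\\
(-iu)^d\sum_g u^{2g-2}(\pi\times\ev)_*[\Mbar^\bullet_{g,r,\beta}(X)]^{\vir}
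\end{gather*}
correspond in $A_*(\Chow_\beta(X)\times X^r)$.
\end{cor}

For primary insertions this answers both forms of the question of \cite[Sec.~5.8]{Ob}.

\subsection{Fano threefolds}
For Fano threefolds, and in particular for the complete intersections of \cite{Ob}, we can say more.

\begin{thm}\label{thm:fano}
Let $X$ be a smooth Fano threefold.
\begin{enumerate}
\item[(i)] Theorem~\ref{thm:main} holds for all $\gamma_j\in A^2(X)\oplus A^3(X)$.
\item[(ii)] There are classes $N_{g,\beta}\in A_d(\Chow_\beta(X))$ of cycles with integer coefficients, zero for all but finitely many $g\in\BZ$, such that
\begin{align*}
\sum_n q^n\,\pi_*[P_{n,\beta}(X)]^{\vir}&=\sum_g N_{g,\beta}\,q^{1-g}(1+q)^{2g-2+d},\\
\sum_g u^{2g-2}\,\pi_*[\Mbar^\bullet_{g,0,\beta}(X)]^{\vir}&=\sum_g N_{g,\beta}\,u^{2g-2}\Big(\frac{\sin(u/2)}{u/2}\Big)^{2g-2+d}.
\end{align*}
\end{enumerate}
\end{thm}

We do not settle the whole of Oberdieck's question. The proof does not reach higher descendents of classes of codimension $0$ or $1$, nor higher descendents at a marking whose position in $X$ is recorded. So the descendent theorem of \cite{Ob} is refined only for the insertions listed above.

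\subsection{Earlier work}
A correspondence in the homology of the Chow variety was proposed by Maulik, Oblomkov, Okounkov and Pandharipande, who treated toric threefolds \cite[Sec.~4.2]{MOOP}. Pardon \cite{Par} proved the homological correspondence, without descendents, whenever $-K_X$ is nef. Theorem~\ref{thm:main} replaces homology by Chow groups and removes the hypothesis on $K_X$. Other recent numerical results include the correspondence for toric pairs \cite{MR} and the rationality of descendent series in superpositive classes \cite{AJ}. The shape of the formulas in Theorem~\ref{thm:fano}(ii) goes back to \cite{Pan,PT}, and numerical integrality on the GW side is due to Zinger \cite{Zi}.

We take from Pardon, and through him from Ionel and Parker \cite{IP}, the strategy of perturbing a neighborhood of the curve, in a way which depends on the curve, until the space of cycles has the expected dimension. We also use his theorem to compare multiplicities at generic points. Two ingredients are added. The first is a perturbation with an algebraic parameter space, which is what gives access to rational equivalence. The second is an argument that cycles with a component of negative Chern number contribute nothing. It replaces the familiar fact that a generic almost complex six-manifold has no such curves.

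The treatment of descendents builds on the comparison of absolute and relative invariants under blow-up in \cite{HLR,HHKQ,Ke}. Compare also the treatment of tangency conditions by blow-ups in \cite{MS}.

\subsection{Contents}
In Section~\ref{sec:covers} we map $X$ finitely to $\p^3$, put the image of each cycle on a complete intersection curve, and form the space of finite covers of these curves. Section~\ref{sec:vir} extends the virtual classes over this space, and Section~\ref{sec:dim} bounds the dimension of the corresponding space of cycles. In Section~\ref{sec:primary} we prove the case $s=0$ of Theorem~\ref{thm:main}, and Corollary~\ref{cor:primary}. Section~\ref{sec:desc} reduces descendents to primary insertions on blow-ups. These blow-ups usually have non-nef anticanonical class, so the general case is needed even when $X$ is Fano. Theorem~\ref{thm:fano} is proven in Section~\ref{sec:fano}.

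\subsection{Conventions}
We work over $\BC$. Chow groups have rational coefficients, extended to $\BC$ when necessary. Maps to Chow varieties are defined on the seminormalization of the reduced source \cite[Ch.~I]{Ko}, which has the same Chow groups. The \emph{Chern number} $c(z)$ of a $1$-cycle $z$ on a threefold is the degree of the tangent bundle on $z$. We often use Jouanolou's trick: every quasi-projective scheme has a torsor under a vector bundle whose total space is affine. Pullback along such a torsor is an isomorphism on Chow groups. The case $\beta=0$ of all statements is trivial.

\section{Covers of space curves}\label{sec:covers}
Fix $X$ and $\beta\neq0$, and write $Z=\Chow_\beta(X)$. A \emph{subcycle} is a non-zero effective cycle $z'$ with $z'\leq z$ for some $z\in Z$. Subcycles form a bounded family.

\subsection{A finite projection}
\begin{lemma}\label{lem:phi}
There are a finite morphism $\varphi:X\to\p^3$ and a surface $\Br\subset\p^3$ such that $\varphi$ is \'etale over the complement of $\Br$, and:
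\begin{enumerate}
\item[(i)] no component of a subcycle is mapped into $\Br$;
\item[(ii)] $\deg\varphi^*\CO(1)|_C>-2\chi(\CO_C)$ for every subscheme $C\subset X$ whose cycle is a subcycle.
\end{enumerate}
\end{lemma}
\begin{proof}
The number $\chi(\CO_C)$ is bounded below for curves of bounded degree. Hence (ii) holds if $\varphi$ is given by four sections of a high power $L$ of an ample bundle. Let $\Br$ be the branch surface. Given $m$, we may assume that $L$ separates $1$-jets at any $2m$ points.

Fix an integral curve $C$. Consider tuples $(\varphi,x_i,y_i)_{i=1}^m$ such that $x_i\in C$, the sets $\{x_i,y_i\}$ are disjoint, $\varphi(x_i)=\varphi(y_i)$, and $\varphi$ is ramified at $y_i$. An index with $x_i\neq y_i$ contributes four parameters and four conditions. An index with $x_i=y_i$ contributes one of each. The conditions are independent, so the space of tuples has dimension at most $4h^0(L)$. If $\varphi(C)\subset\Br$, its fiber over $\varphi$ has dimension at least $m$. Such $\varphi$ therefore have codimension at least $m$. Taking $m$ larger than the dimension of the family of subcycles gives (i) for general $\varphi$.
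\end{proof}

\subsection{Chow forms}
Let $\mathrm{Gr}$ be the Grassmannian of lines in $\p^3$ and put
\[ \Pi=\bigsqcup_{1\leq e\leq\deg\varphi_*\beta}\p H^0(\mathrm{Gr},\CO(e)). \]
An effective $1$-cycle on $\p^3$ of degree $e$ in this range has a Chow form in $\Pi$. More generally, a flat family of $1$-dimensional sheaves or a family of stable maps over any base $S$ has a Chow form $S\to\Pi$, compatibly with base change \cite{KM}. The Chow form of an object on a finite cover means the Chow form of its image in $\p^3$.

For $b\in\Pi$ let $F_j(b;x)$ be the coefficients of $b(x\wedge y)$ as a polynomial in $y\in\BC^4$. If $b$ is the Chow form of a cycle, the forms $F_j(b;-)$ cut out its support as a set.

Let $B$ be smooth and let $G_1,G_2$ be sections of line bundles on $B\times\p^3$. We call $(G_1,G_2)$ \emph{admissible} if, over each $b\in B$, its zero locus meets $\Br$ in a finite set. This is an open condition on $b$. In this case
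\[ W=\{G_1^2=G_2^2=0\}\subset B\times\p^3 \]
is a flat family of complete intersection curves, none of which has a component in $\Br$. Because of the squares, each $W_b$ has embedding dimension $3$ at every point.

\begin{lemma}\label{lem:G}
On each component of $\Pi$ put $G_i=\sum_ja_{ij}F_j$ for $i=1,2$, where the $a_{ij}$ are general forms of large degree on $\p^3$. If $b,b'$ are the Chow forms of any two subcycles, then $\{G_1(b)=G_2(b')=0\}\cap\Br$ is finite.
\end{lemma}
\begin{proof}
Fix the two subcycles and remove from $\Br$ the finitely many points on their images. If the $a_{ij}$ have degree at least $m$, vanishing at $m$ distinct remaining points imposes $2m$ independent linear conditions on the $a_{ij}$. The points move in $2m$ dimensions. If the intersection is infinite, there is an $m$-dimensional family of such points. So the bad $(a_{ij})$ have codimension at least $m$, and we take $m$ large.
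\end{proof}

We use two admissible pairs. The first is $(G_1,G_2)$, over the open set $B\subset\Pi$ where it is admissible. The second is
\[ \big(G_1(b_1)G_1(b_2),\ G_2(b_1)G_2(b_2)\big), \]
over the open set $B'\subset B\times B$ where it is admissible. Call the associated curves $W$ and $W'$. Then $W'_{(b_1,b_2)}$ contains $W_{b_1}$ and $W_{b_2}$. By Lemma~\ref{lem:G}, $B$ contains the Chow forms of all subcycles, and $B'$ contains all pairs of them.

\subsection{The space of covers}
Choose an embedding $X\subset\p^N$ and regard $X$ as a subvariety of $\p^3\times\p^N$. By Serre vanishing we may assume $H^1(\mathcal G\otimes\CO(0,1))=0$ whenever $\mathcal G$ is
\begin{itemize}
\item the structure sheaf of $\varphi^{-1}(W_b)$ or of $\varphi^{-1}(W'_{(b_1,b_2)})$, or
\item the ideal of $\varphi^{-1}(W_{b_i})$ in $\varphi^{-1}(W'_{(b_1,b_2)})$.
\end{itemize}

\begin{defn}
Let $b:H\to B$ be the open subscheme of the relative Hilbert scheme which parametrizes subschemes $V\subset W_b\times\p^N$ such that
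\begin{enumerate}
\item[(a)] $V\to W_b$ is a finite flat local complete intersection morphism, \'etale at the generic points of $V$;
\item[(b)] $V$ has embedding dimension at most $3$ at every point;
\item[(c)] $H^1(V,\CO(0,1))=0$.
\end{enumerate}
\end{defn}

The curves $\varphi^{-1}(W_b)$ define a section $\sigma:B\to H$. We keep only the connected components of $H$ which meet $\sigma$. Let $V\to H$ be the universal curve. Its projection to $\p^3$ is again called $\varphi$. Define $\sigma':B'\to H'$ in the same way from $W'$. Restricting a cover to $W_{b_i}$ gives maps $\rho_1,\rho_2:H'\to H$.

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item[(i)] $H\to B$ and $H'\to B'$ are smooth.
\item[(ii)] Let $w\in H$ and $\dot b\in T_{b(w)}B$. Every flat first order deformation of the cover $V_w\to W_{b(w)}$ over $\dot b$ is induced by a vector in $T_wH$.
\item[(iii)] The maps $H'\to H\times_BB'$ induced by $\rho_1$ and $\rho_2$ are smooth along $\sigma'$.
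\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the normal bundle of $V_w$ in $W_b\times\p^N$. By (a) and the Euler sequence there is a generically surjective map $\CO(0,1)^{N+1}\to\mathcal N$. So $H^1(\mathcal N)=0$, which proves (i). In (ii), the line bundle $\CO(0,1)$ extends because $V_w$ is a curve, and its sections extend by (c). In (iii), the same generic surjection gives $H^1(\mathcal G\otimes\mathcal N)=0$ for the ideals $\mathcal G$ above. Hence the maps are surjective on tangent spaces relative to $B'$.
\end{proof}

We shrink $H'$ so that (iii) holds everywhere. We write $\mathsf r$ for the relative dimension of $H\to B$. It is locally constant, and it is the codimension of $\sigma$.

\subsection{Thickenings}
Let $T$ be an affine scheme of finite type over $H$. A \emph{thickening} over $T$ is a formal scheme $Y$, finite and flat over the completion of $T\times\p^3$ along $W_T$, whose restriction to $W_T$ is $V_T$. We write $V_j\subset Y$ for the preimage of the $j$-th infinitesimal neighborhood of $W_T$. Over $\sigma$, the completion of $X$ is a thickening.

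\begin{lemma}\label{lem:thick}
A thickening over a closed subscheme $T_0\subset T$, possibly empty, extends to $T$. Every thickening is locally the completion of a smooth $T$-scheme of relative dimension $3$.
\end{lemma}
\begin{proof}
The complex $\BL=\BL_{V_T/W_T}$ is perfect of amplitude $[-1,0]$. It is acyclic off the ramification locus, which is finite over $T$ and hence affine. So for coherent $\mathcal J$ we have $\Ext^2(\BL,\mathcal J)=0$, and $\Ext^1(\BL,-)$ is right exact. The first fact lets us extend $V_j$ to $V_{j+1}$. The extensions form a torsor under an $\Ext^1$, so the second fact lets us prescribe the extension over $T_0$.

Locally $Y$ is obtained by lifting the $N$ equations of $V_T$ in $W_T\times\p^N$. Their differentials are independent by (b), since $W_b$ has embedding dimension $3$.
\end{proof}

On the subscheme $\{G_1=G_2=0\}$ of $V$ we have $\Omega_{Y/T}=\Omega_{V/H}$. Hence a cycle on $V_w$ has a Chern number which does not depend on the thickening.

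\section{Virtual classes}\label{sec:vir}
Let $Z^+\subset H\times\Chow(\p^3\times\p^N)$ be the reduced scheme of pairs $(w,z)$, where $z$ is an effective $1$-cycle on $V_w$ with Chow form $b(w)$. It is finite over $H$. Its fiber over $\sigma$ consists of the cycles on $X$ with Chow form in $B$, and contains $Z$ as an open and closed subset. Our aim is to extend the two virtual classes from $Z$ to $Z^+$.

\subsection{Moduli spaces}
Let $Y$ be a thickening over a smooth affine $T$. Fix an integer $n$ or $g$. Let $M(Y)$ be the stack of stable pairs of Euler characteristic $n$, or of possibly disconnected stable maps of genus $g$ as in the introduction, on the fibers of $Y\to T$, subject to the condition:
\begin{center}
the Chow form of the family equals $b$, as a morphism to $\Pi$.
\end{center}
By definition, a family over a base of finite type is supported on some $V_j$.

\begin{lemma}
$M(Y)$ is a Deligne-Mumford stack, proper over $T$, with quasi-projective coarse space.
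\end{lemma}
\begin{proof}
We claim that the images of these objects in $\p^3$ lie in a finite type open substack of the stack of maps, or of sheaves. For maps this is clear. A pure sheaf of degree $e$ supported on a fiber of $V$ is killed by $(G_1,G_2)^e$. So the stable pairs over geometric points all lie on one $V_j$, and form a bounded family.

On this finite type stack, a power of the ideal $(F_j)$ of the universal Chow form kills the universal object. Hence all families in $M(Y)$ lie on one $V_j$. Thus $M(Y)$ is closed in the moduli space of stable maps or pairs of the projective $T$-scheme $V_j$.
\end{proof}

We need a local version of \cite[Thm.~2.7]{PT}.

\begin{lemma}\label{lem:pairs}
Let $S\subset\overline S$ be a square zero extension of affine $T$-schemes of finite type. Let $I=[\CO\xrightarrow{s}F]$ be a family of stable pairs on $Y_S$. Every extension $\overline I$ of $I$ to $Y_{\overline S}$, as a perfect complex with trivialized determinant, comes from a unique extension of the pair.
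\end{lemma}
\begin{proof}
We work on the spectrum of the ring of an affine chart of $Y_{\overline S}$. Off $V$, the complex $\overline I$ is a line bundle, and the determinant identifies it with $\CO$. We show that this identification extends uniquely to a map $\overline I\to\CO$. The cone of that map restricts to $F$, so it is a flat sheaf. By uniqueness the local pairs glue.

It suffices to prove $\Ext^{\leq1}(I,R\Gamma_V(\CO\otimes J))=0$ for every coherent $\CO_S$-module $J$. We have $R\Gamma_V(\CO\otimes J)=\mathcal H[-2]$, where $\mathcal H$ is the increasing union of the modules $\CO/(G_1^j,G_2^j)\otimes J$. As $I$ has cohomology in degrees $0$ and $1$, the only group to consider is $\Hom(\coker s,\mathcal H)$. The curves $\{G_1^j=G_2^j=0\}$ are flat over $S$ with Cohen-Macaulay fibers. So $\mathcal H$ has no non-zero section whose support is quasi-finite over $S$, and the group vanishes.
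\end{proof}

\subsection{Obstruction theories}
Write $M=M(Y)$, and let $p$ denote the projection to $M$ from the universal target or curve. Let $\BE$ be the usual obstruction complex, that is, the dual of
\[ Rp_*\RHom(I,I)_0[1]\qquad\text{or}\qquad Rp_*\RHom([f^*\Omega_{Y/T}\to\Omega_{C/M}],\CO_C)[1]. \]
It is perfect of amplitude $[-1,0]$, and by Riemann-Roch its rank is the Chern number. For maps this is standard. For pairs, $\RHom(I,I)_0$ is perfect and supported on some $V_j$. Over a closed point its cohomology sheaves lie in degrees $1$ and $2$, by \cite[Lemma~1.15]{PT} and because $I$ has Tor-amplitude $[-1,1]$. The sheaf in degree $2$ has finite support, since the ideal of a Cohen-Macaulay curve has projective dimension one. This gives the amplitude.

\begin{prop}\label{prop:pot}
Let $\widetilde M\to M$ be the pullback of a Jouanolou torsor over the coarse space. Then $\widetilde M$ has a perfect obstruction theory relative to $T$ with $K$-theory class $\BE-b^*\Omega_\Pi+\Omega_{\widetilde M/M}$.
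\end{prop}
\begin{proof}
Consider the derived moduli functor of prestable maps to $Y/T$, or of perfect complexes on $Y/T$ with trivialized determinant. The latter is the limit of the same functors for the flat projective families $V_j/T$. Along $M$, its deformations with coefficients in a coherent module $J$ are governed by $\BE^\vee\otimes J$; see \cite{STV} for the determinant. This gives a map $\BE\to\BL_{M/T}$ to the truncated cotangent complex. Let $K$ be its cone.

Let $S$ be affine and \'etale over $M$. Then $\Ext^1(K,J)$ classifies square zero extensions $\overline S$ of $S$ by $J$ over $T$, together with an extension of the map or complex, and $\Hom(K,J)$ is their automorphism group. By Lemma~\ref{lem:pairs} we may read ``pair'' for ``complex''. Since $M$ is a subfunctor of the functor of all pairs or maps, $\Hom(K,J)=0$. Thus $h^0(K)=0$.

The Chow form of an extended family and the map $b$ are two maps $\overline S\to\Pi$ which agree on $S$. Their difference defines a natural homomorphism
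\[ \Hom(h^{-1}(K),J)=\Ext^1(K,J)\longrightarrow\Hom(b^*\Omega_\Pi,J). \]
If the difference vanishes, then $\overline S$ maps to $M$, so the extension is trivial. The homomorphism is therefore injective, and it comes from a surjection $b^*\Omega_\Pi\to h^{-1}(K)$.

Let $\widetilde K$ be the cone of $\BE\to\BL_{\widetilde M/T}$. Its $h^0$ is $\Omega_{\widetilde M/M}$, and its $h^{-1}$ is pulled back from $K$. Quasi-coherent sheaves on $\widetilde M$ have no higher cohomology. So there is a map $\Omega_{\widetilde M/M}\oplus b^*\Omega_\Pi[1]\to\widetilde K$ which is bijective on $h^0$ and surjective on $h^{-1}$. Its homotopy fiber product with $\BL_{\widetilde M/T}\to\widetilde K$ is the required obstruction theory.
\end{proof}

Let $[M(Y)]^{\vir}$ be the class whose pullback to $\widetilde M$ is the virtual class \cite{BF} of this obstruction theory. By Siebert's formula \cite[Thm.~4.6]{Si}, a virtual class depends only on the space and on the $K$-theory class of the obstruction theory. Hence $[M(Y)]^{\vir}$ does not depend on the choices in the proof. By \cite[Prop.~7.2]{BF} it is compatible with Gysin pullback along maps $T'\to T$ of smooth affine varieties.

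\begin{prop}\label{prop:nu}
For each $n$, and for each $g$, there is a class $\nu\in A_*(Z^+)$, of dimension $\mathsf r+c$ where the Chern number is $c$, such that:
\begin{enumerate}
\item[(i)] for every thickening $Y$ over a smooth affine $T$, the Gysin pullback of $\nu$ along $T\to H$ is $\pi_*[M(Y)]^{\vir}$;
\item[(ii)] the part of $\sigma^!\nu$ on $Z$ is $\pi_*[P_{n,\beta}(X)]^{\vir}$, respectively $\pi_*[\Mbar^\bullet_{g,0,\beta}(X)]^{\vir}$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:thick}, any two thickenings over $T$ are the fibers at $0$ and $1$ of a thickening over $T\times\mathbb A^1$. So the class $\pi_*[M(Y)]^{\vir}\in A_*(Z^+\times_HT)$ is independent of $Y$. Define $\nu$ by taking for $T$ a Jouanolou torsor over $H$. Every map from an affine scheme to $H$ lifts to this torsor, which gives (i).

For (ii), let $T$ be a Jouanolou torsor over $B$, mapped to $H$ by $\sigma$, and let $Y$ be the completion of $T\times X$. Over $Z$, the stack $M(Y)$ is the pullback of the torsor $T\to B$ to the usual moduli space of $X$. Its absolute obstruction theory has class $\BE-\Omega_\Pi+\Omega_T=\BE+\Omega_{T/B}$. Siebert's formula identifies its virtual class with the pullback of the usual one.
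\end{proof}

\section{The dimension estimate}\label{sec:dim}
We call a point $(w,z)\in Z^+$ \emph{non-special} if the reduced support $C$ of $z$ satisfies $H^1(C,\varphi^*\CO(1))=0$.

\begin{lemma}\label{lem:nbhd}
There is an open set $Z^\circ\subset Z^+$, with fiber $Z$ over $\sigma$, all of whose points are non-special of Chern number $d$. Moreover, each component of a cycle in $Z^\circ$ has the Chern number of some subcycle.
\end{lemma}
\begin{proof}
Decompose $Z^+$ into finitely many irreducible strata on which $h^1(C,\varphi^*\CO(1))$, and the multiplicities and Chern numbers of the components, are constant. Remove the closures of those strata whose closure misses $Z$. Remove also the part of the fiber over $\sigma$ which is not in $Z$.

The geometric generic cycle of a remaining stratum specializes to a point of $Z$. Let $C$ be its support. Each subcurve $C'\subset C$ has a flat limit in $X$ whose cycle is a subcycle. This gives the statements on Chern numbers. With $L=\varphi^*\CO(1)$, Lemma~\ref{lem:phi}(ii) also gives $\deg L|_{C'}>-2\chi(\CO_{C'})$.

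If $H^1(C,L)\neq0$, there is a non-zero map $L|_C\to\omega_C$. It induces an injection $L|_{C'}\to\omega_{C'}$ for some subcurve $C'$. Comparing Euler characteristics gives $\deg L|_{C'}\leq-2\chi(\CO_{C'})$, a contradiction.
\end{proof}

\begin{prop}\label{prop:dim}
Let $\Sigma\subset Z^+$ be an irreducible subvariety whose general point $(w,\sum_im_iC_i)$ is non-special. Then
\[ \dim\Sigma\leq\mathsf r+\sum_ic(C_i). \]
If equality holds, then the curve $C=\bigcup_iC_i$ is smooth.
\end{prop}
\begin{proof}
Choose a thickening near $w$ and let $Y$ be its fiber at $w$. Let $f:\widetilde C\to Y$ be the normalization of $C$, and let $N_f=\coker(T_{\widetilde C}\to f^*T_Y)$. Then $\chi(N_f)=\sum_ic(C_i)$. Let $\mathcal T$ be the space of first order deformations of $(w,f)$, where the domain may vary. There is an exact sequence
\begin{equation}\label{tangent}
0\to H^0(N_f)\to\mathcal T\to T_wH\xrightarrow{\ \mathrm{ob}\ }H^1(N_f).
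\end{equation}
The $G_i$ vanish on $C$, so the $G_i^2$ vanish on any first order deformation of $f$, even a local one. Hence $\mathcal T$ and $\mathrm{ob}$ depend only on the family $V$, and they may be computed in any thickening.

Let $\theta:\mathcal T\to T_{b(w)}\Pi$ be the derivative of the Chow form of $\sum_im_if_*\widetilde C_i$ minus the derivative of $b$. After shrinking $\Sigma$ and passing to an \'etale cover, the maps $f$ form a family over $\Sigma$. Its classifying map is quasi-finite, so at a general point $T\Sigma$ embeds in $\ker\theta$.

To produce tangent vectors, let $\mathcal Q=\coker(d\varphi:T_Y\to\varphi^*T_{\p^3})$. It is supported at finitely many points of the space underlying $Y$. A section $v$ of $\mathcal Q$ is represented by local sections $v_a$ of $\varphi^*T_{\p^3}$ with $v_a-v_{a'}\in T_Y$. Gluing trivial deformations along these differences gives a first order deformation $Y_\epsilon$ of $Y$, with a map $\varphi_\epsilon$ locally equal to $\varphi+\epsilon v_a$. For any $\dot b$, the cover $\varphi_\epsilon^{-1}(W_{b+\epsilon\dot b})$ is induced by some vector $\dot w(v,\dot b)\in T_wH$, by Lemma~\ref{lem:H}(ii).

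\medskip\noindent\emph{Step 1: $\mathrm{ob}$ is surjective.}
Up to sign, $\mathrm{ob}(\dot w(v,0))$ is the image of $v$ under
\[ H^0(\mathcal Q)\to H^0(\mathcal Q|_C)\to H^1(C,T_Y)\to H^1(\widetilde C,f^*T_Y)\to H^1(N_f). \]
The second arrow comes from the sequence $0\to T_Y|_C\to\varphi^*T_{\p^3}|_C\to\mathcal Q|_C\to0$, which is exact because $\varphi$ is generically \'etale along $C$. By the Euler sequence $H^1(C,\varphi^*T_{\p^3})=0$, so this arrow is surjective. The first arrow is surjective because $\mathcal Q$ has finite support. The last two are induced by generically surjective maps of sheaves on a curve.

\medskip\noindent\emph{Step 2: $\theta$ is surjective.}
The constant deformation of $f$ lies over $\dot w(0,\dot b)$, and $\theta$ sends it to $-\dot b$. Together with \eqref{tangent} and Step 1 this gives
\begin{equation}\label{kertheta}
\dim\ker\theta=\dim H+\chi(N_f)-\dim\Pi=\mathsf r+\sum_ic(C_i).
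\end{equation}

\noindent\emph{Step 3: if $C$ is singular at $x$, then $T\Sigma\neq\ker\theta$.}
Either $f(p)=f(p')=x$ with $p\neq p'$, or $f(p)=x$ and $df(p)=0$. As our point of $\Sigma$ is general, this condition persists along $\Sigma$, with moving points $p,p'$. Choose a germ $\xi$ of a section of $f^*T_Y$ along $f^{-1}(x)$ such that, in local coordinates,
\[ \xi(p)-\xi(p')\notin\BC f'(p)+\BC f'(p'),\qquad\text{respectively}\qquad\xi'(p)\notin\BC f''(p). \]
This is possible because $\dim Y=3$. The condition does not persist for $f+\epsilon\xi$.

It remains to extend $f+\epsilon\xi$ to an element of $\ker\theta$. Put $\xi=0$ near all other points where $C$ is singular or $\varphi$ is ramified. Since $H^1(C,\varphi^*T_{\p^3})=0$, there is a section $\eta$ of $f^*\varphi^*T_{\p^3}$ which has the same image as $d\varphi(\xi)$ in $(f_*\CO_{\widetilde C}/\CO_C)\otimes\varphi^*T_{\p^3}$. Near each of these finitely many points we can therefore write $\eta=d\varphi(\xi)+f^*v_a$. Elsewhere put $v_a=0$ and $\xi=d\varphi^{-1}(\eta)$. The $v_a$ define a section $v$ of $\mathcal Q$, and the local maps $f+\epsilon\xi$ glue to a deformation of $f$ into $Y_\epsilon$. Let $\dot b$ be the derivative of its Chow form. This deformation, over $\dot w(v,\dot b)$, lies in $\ker\theta$ but not in $T\Sigma$.
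\end{proof}

\section{The primary correspondence}\label{sec:primary}
Let $Z^-\subset Z^\circ$ be the set of cycles which have a component of negative Chern number. It is closed, because a limit of such a component again has one. On the complement we have $\sum_ic(C_i)\leq\sum_im_ic(C_i)=d$. So Proposition~\ref{prop:dim} gives
\[ \dim(Z^\circ\setminus Z^-)\leq\mathsf r+d. \]
Let $\Sigma_1,\dots,\Sigma_l$ be the closures in $Z^\circ$ of the components of $Z^\circ\setminus Z^-$ of this dimension. They do not depend on $n$ or $g$. By the excision sequence, each of the classes $\nu$ can be written as
\begin{equation}\label{decomp}
\nu|_{Z^\circ}=\sum_j\mathrm{mult}_{\Sigma_j}(\nu)\,[\Sigma_j]+\nu^-,
\end{equation}
where $\nu^-$ is pushed forward from $Z^-$.

\subsection{Negative components}
The locus $Z^-$ can have excess dimension. It does not contribute, however.

\begin{prop}\label{prop:neg}
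The Gysin map $\sigma^!$ vanishes on $A_*(Z^-)$.
\end{prop}

\begin{lemma}\label{lem:small}
Let $D\to S\to H$ be morphisms, where $\dim S<\mathsf r$ over each component of $H$. Then $\sigma^!$ vanishes on $A_*(D)$.
\end{lemma}
\begin{proof}
It suffices to show $\sigma^![D]=0$ when $D$ and $S$ are integral and $D\to S$ is dominant. Gysin maps commute with proper pushforward, so after birational modifications of $S$ and $D$ we may assume that $S$ is smooth. Then $[D]=\Delta_S^!([D]\times[S])$. By commutativity of Gysin maps \cite[Thm.~6.4]{Fu} we get $\sigma^![D]=\Delta_S^!([D]\times\sigma^![S])$. The class $\sigma^![S]$ has negative dimension.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:neg}]
Let $S\subset Z^+$ be the closure of the set of non-special integral curves of negative Chern number. Proposition~\ref{prop:dim} gives $\dim S<\mathsf r$. We use $H'$ to compare a cycle with one of its negative components.

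Let $D$ be the normalization of the closure in $Z^\circ\times\Chow(\p^3\times\p^N)$ of the set of triples $(w,z,z')$, where $z'$ is an integral component of $z$ with $c(z')<0$. The map $D\to Z^-$ is proper and surjective, so it suffices to treat $A_*(D)$.

Let $b'$ be the Chow form of $z'$. Over $\sigma$ the cycle $z'$ is a subcycle, so $(b(w),b')\in B'$ there. We may therefore replace $D$ by the open set where this holds. Define
\[ D'=D\times_{H\times_BB'}H', \]
using $\rho_1$. By Lemma~\ref{lem:H}(iii) the projection $e:D'\to D$ is smooth. As $\sigma'$ lifts $\sigma$, functoriality \cite[Prop.~6.5]{Fu} gives $\sigma^!=\sigma'^!\circ e^*$.

The cycle $z'$ lies over $W_{b'}$. So $(w',z,z')\mapsto(\rho_2(w'),z')$ is a morphism $D'\to Z^+$. Since $e$ is flat, on a dense subset of $D'$ the cycle $z'$ is an integral component of $z$. It is then non-special and has negative Chern number. Hence this morphism factors through $S$.

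Since $\rho_2$ is smooth, $\sigma'$ is the composite of the regular embeddings $B'\subset\rho_2^{-1}(\sigma(B))\subset H'$. The Gysin map of the second one is the map $\sigma^!$ attached to $D'\to S\to H$. It vanishes by Lemma~\ref{lem:small}. Thus $\sigma'^!=0$ on $A_*(D')$.
\end{proof}

\subsection{Multiplicities}
We use Pardon's theorem in the following form. A cycle is \emph{semi-Fano} if all of its components have non-negative Chern number.

\begin{thm}[{\cite[Thm.~1.7]{Par}}]\label{thm:pardon}
Let $\mathcal Y\to T$ be a family of complex analytic threefolds, not necessarily proper, over a complex manifold. Let $\gamma$ be a compactly supported cohomology class on the space of compact semi-Fano cycles of Chern number $d$ in the fibers. Then the pairings of $\gamma$ with the relative virtual classes of stable pairs and of stable maps, summed with weights $(-q)^{-d/2}q^n$ and $(-iu)^du^{2g-2}$, correspond.
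\end{thm}

\begin{prop}\label{prop:mult}
For each $j$, the two series formed with these weights from the numbers $\mathrm{mult}_{\Sigma_j}(\nu)$ correspond.
\end{prop}
\begin{proof}
Let $\zeta=(w,z)$ be a general point of $\Sigma_j$, and let $T\subset H$ be a small affine neighborhood of $w$. By Proposition~\ref{prop:nu}(i) we may compute with any thickening over $T$, and we choose a convergent one. On an affine neighborhood of the finitely many ramification points of $V_w$, lift the $N$ equations of $V$ to regular functions on an open subset of $T\times\p^3\times\p^N$. Elsewhere take the unique \'etale extension of the cover. This defines a thickening $Y$. The same two pieces glue as analytic germs along the compact curve $V_w$. After shrinking $T$ analytically, $Y$ is thus the completion of an analytic family of threefolds $\mathcal Y\to T$. It has a map to $T\times\p^3$ under which the preimage of $W$ is $V$.

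The Chow form and $b$ map the relative cycle space of $\mathcal Y$ to $\Pi\times\Pi$. The preimage of the diagonal is $Z^+$ in the cycle space, and $M(Y)$ in the moduli space. The Gysin pullback along the diagonal of the virtual class of $\mathcal Y/T$ is the homology class of $[M(Y)]^{\vir}$. Indeed, on $\widetilde M$ both come from obstruction theories with the $K$-theory class of Proposition~\ref{prop:pot}.

The map $\Sigma_j\to H$ is finite, hence unramified at $\zeta$. Choose a map $T\to\BC^{\mathsf r+d}$ which gives local coordinates on $\Sigma_j$ centered at $\zeta$. Then $\zeta$ is an isolated point of the preimage of $\Delta_\Pi\times\{0\}$ in the cycle space. The pullback of the Thom class of $\Delta_\Pi\times\{0\}$ defines a class $\gamma$ supported at the semi-Fano cycle $\zeta$. Its pairing with each virtual class is $\mathrm{mult}_{\Sigma_j}(\nu)$. Now apply Theorem~\ref{thm:pardon}.
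\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $s=0$]
Apply $\sigma^!$ to \eqref{decomp}. By Propositions~\ref{prop:nu}(ii) and~\ref{prop:neg}, the pushforward to $Z$ of each virtual class of $X$ equals
\begin{equation}\label{final}
\sum_j\mathrm{mult}_{\Sigma_j}(\nu)\,\sigma^![\Sigma_j]\ \in A_d(Z).
\end{equation}
The finitely many classes $\sigma^![\Sigma_j]$ are the same for both theories, and their coefficients correspond by Proposition~\ref{prop:mult}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:primary}}
For a subvariety $S\subset Z$ with generic cycle $z$, let $U[S]$ be the closure in $Z\times X^r$ of the cycle $z\times\dots\times z$. It has dimension $\dim S+r$.

Let $S'$ be a subvariety of the unmarked moduli space of pairs or maps. For pairs, cap $[S'\times X^r]$ with $\prod_i\ch_2(\BF_i)$. For maps, take the flat pullback of $[S']$ to the space with $r$ markings and evaluate. In both cases we get a class of dimension $\dim S'+r$ on the $r$-th fiber power of the support over $S'$. This fiber power has the same dimension, so the class is determined over the generic point of $S'$, where it is $z\times\dots\times z$. Hence its image in $A_*(Z\times X^r)$ is $U(\pi_*[S'])$.

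Every effective cycle is the cycle of a stable pair. So every $S$ is the generically finite image of some $S'$, and the formula just proven shows that $U$ preserves rational equivalence. The two series of the corollary are the images of $\PT^X_\beta(1)$ and $\GW^X_\beta(1)$ under the linear map $U$. \qed

\section{Descendents}\label{sec:desc}
We show that primary insertions on the blow-up of a point or of a free rational curve generate all descendents of that center.

\subsection{A genus zero computation}
Let $\kappa\in\{2,3\}$ and let $h$ be the hyperplane class of $\p^\kappa$. Write each $j\geq0$ as $j=\kappa(m-1)+a$ with $0\leq a<\kappa$. For $\mathbf t=\sum_kt_k\tau_k(h^\kappa)$ put
\[ \mathcal F_j(t)=\sum_{l\geq1}\frac1{l!}\big\langle\,(m,h^{\kappa-1-a})\,\big|\,\mathbf t^l\,\big\rangle^{(\p^\kappa,\p^{\kappa-1})}_{0,m}. \]
These are connected genus zero invariants of degree $m$ with one relative marking. If $t_k$ has degree $k+\kappa-1$, then $\mathcal F_j$ is homogeneous of the same degree as $t_j$.

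\begin{lemma}\label{lem:genus0}
\begin{enumerate}
\item[(i)] The coefficient of $t_j$ in $\mathcal F_j$ is non-zero. Hence $t\mapsto\mathcal F(t)$ is invertible.
\item[(ii)] If $\mathcal F(t)=(s,0,0,\dots)$, then $t_{(\kappa-1)(l-1)}$ is a non-zero multiple of $s^l$, for all $l\geq1$.
\item[(iii)] If $\kappa=3$ and $\mathcal F(t)=(s,s',0,\dots)$ with $s'^2=0$, then $t_{2l-1}$ is a non-zero multiple of $s's^{l-1}$, for all $l\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite{ACW}, in any bounded range of degrees these invariants equal the genus zero invariants of the $R$-th root stack of $\p^\kappa$ along the hyperplane, for $R$ large and divisible. This stack is toric. Extend its fan by vectors $k^{(1)},\dots,k^{(p)}\in\BZ_{>0}^\kappa$ in the cone of the fixed point off the hyperplane. Modulo $Q^R$, the extended $I$-function is
\[ I=\mathsf z\sum_{m\geq0}\ \sum_{l_1,\dots,l_p\geq0}Q^m\varepsilon_m\prod_{e=1}^p\frac{s_e^{l_e}}{l_e!\,\mathsf z^{l_e}}\ \prod_{i=1}^\kappa\Big[m-\sum_el_ek^{(e)}_i\Big],
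\qquad[n]=\frac{\prod_{b\leq0}(h+b\mathsf z)}{\prod_{b\leq n}(h+b\mathsf z)}. \]
Here $\varepsilon_0=1$. For $m>0$, $\varepsilon_m$ is $R/(h+m\mathsf z)$ times the unit of a twisted sector, on which $h^\kappa=0$. The factor $[n]$ is homogeneous of degree $-n$ in $(h,\mathsf z)$, and it is divisible by $h$ if $n<0$.

By the mirror theorem of \cite{CCIT}, $I(-\mathsf z)$ lies on Givental's cone. We use the following consequence. Suppose the part of $I$ with non-negative powers of $\mathsf z$ is $\mathsf z+\sum_kt_k(-\mathsf z)^kh^\kappa$, with $t_k$ independent of $Q$. Then for $m>0$ the coefficient of $Q^mh^a\mathsf z^{-1}$ is a non-zero constant times $\mathcal F_{\kappa(m-1)+a}(t)$.

For (i), take one vector with $a$ entries $m+1$ and $\kappa-a$ entries $m$, and work modulo $s_1^2$. Apart from $\mathsf z$, the terms without $s_1$ have degree at most $-2$. The coefficient of $s_1Q^{m'}$ is a non-zero multiple of $\mathsf z^jh^\kappa$ for $m'=0$, and it vanishes for $0<m'<m$. It equals $\varepsilon_mh^a$ for $m'=m$, and it has degree at most $-2$ for $m'>m$. This proves (i).

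For (ii), take $k^{(1)}=(1,\dots,1)$. For $l\geq1$ the coefficient of $s_1^lQ^0$ is
\[ \pm\frac{(l-1)!^\kappa}{l!}\,\mathsf z^{(\kappa-1)(l-1)}h^\kappa. \]
For $m>0$ the coefficient of $s_1^lQ^m$ vanishes unless $l\leq m$, and then it has degree $(\kappa-1)l-\kappa m\leq-m$. So only $l=m=1$ contributes to $\mathsf z^{-1}$. Thus $\mathcal F_0$ is a non-zero multiple of $s_1$ and the other $\mathcal F_j$ vanish. With (i) this proves (ii).

For (iii), add $k^{(2)}=(1,1,2)$ and work modulo $s_2^2$. The coefficient of $s_2s_1^{l-1}Q^0$ is $\pm(l-1)!\,l!\,\mathsf z^{2l-1}h^3$. For $m>0$ the coefficient of $s_2s_1^{l-1}Q^m$ vanishes unless $l\leq m$. It has degree $2l-3m+1$, and it is divisible by $h$ if $l=m$. So it involves only negative powers of $\mathsf z$. Only $l=m=1$ contributes to $\mathsf z^{-1}$, with a non-zero multiple of $h$.
\end{proof}

\subsection{Caps}
Let $\Gamma\subset X$ be a point or a smooth free rational curve. Let $\kappa$ be its codimension and $N$ its normal bundle. Put $\mathbf P=\p(N\oplus\CO)$ and $E=\p(N)\subset\mathbf P$. Both are toric. We introduce two graded polynomial algebras over $\BK$.
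\begin{itemize}
\item $\mathsf A$ is generated by the $\tau_k(\Gamma)$. If $\Gamma$ is a curve, we add the $\tau_k(\pt)$, where $\pt$ is a point of $\Gamma$. We set $\deg\tau_k(\gamma)=k+\mathrm{codim}(\gamma)-1$.
\item $\mathsf F$ is generated by the weighted parts $(m,\delta)$, where $m\geq1$ and $\delta$ runs over a homogeneous basis of $A^*(E)$. We set $\deg(m,\delta)=\kappa m-1+\deg\delta$. The monomials of $\mathsf F$ are the relative conditions along $E$.
\end{itemize}
If $\Gamma$ is a curve, we adjoin to both algebras a variable $\mathsf w$ of degree $c(\Gamma)>0$, which records the degree over $\Gamma$. Let $h\in A^1(E)$ be a relative hyperplane class. Write $y_j=(m,h^a)$ for $j=\kappa(m-1)+a$.

Regard $\D\in\mathsf A$ as an insertion along the zero section of $\mathbf P$. Let $\mathsf v(\D)\in\mathsf F$ be the sum, over all curve classes and all relative conditions $\mu$, of
\[ \mu\cdot(\text{gluing factor})\cdot(\text{normalized series of $(\mathbf P,E)$ with insertion $\D$ and condition $\mu^\vee$}). \]
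This map is linear over $\BK[\mathsf w]$, and a dimension count shows that it is graded.

The numerical descendent correspondence holds for toric threefolds \cite{PP1}, and for $\p^1$-bundles over a toric surface relative to a section \cite{PP2}. Inverting the degeneration to the normal cone of $E$ gives it for $(\mathbf P,E)$; see \cite[Sec.~6.3, Step~1]{Ob}. Hence $\mathsf v(\D)=\mathsf v_{\PT}(\D)=\mathsf v_{\GW}(\overline\D)$.

\begin{lemma}\label{lem:v}
The map $\mathsf v$ is bijective. The monomial $\tau_{(\kappa-1)(l-1)}(\Gamma)$ has non-zero coefficient in $\mathsf v^{-1}(y_0^l)$. If $\Gamma$ is a point, then $\tau_{2l-1}(\Gamma)$ has non-zero coefficient in $\mathsf v^{-1}(y_1y_0^{l-1})$.
\end{lemma}
\begin{proof}
The graded pieces are finite dimensional, so we may set $\mathsf w=0$ and extend scalars to $\BC((u))$. By the homogeneity and triangularity of $\widetilde{\mathsf K}$ \cite{PP1}, formula \eqref{bar} defines a graded algebra automorphism of $\mathsf A$. It sends $\tau_k(\gamma)$ to $(iu)^{-k}\tau_k(\gamma)$ plus monomials in descendents of lower order. So it suffices to prove the claims for $\mathsf v_{\GW}$.

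Rescale the generators of $\mathsf F$ by suitable monomials in $u$. Then $\mathsf v_{\GW}$ sends the exponential of a general linear form in the descendents to the exponential of a sum of connected invariants. Those of genus $g$ with $\ell$ relative markings carry the factor $u^{2g-2+2\ell}$. Always $\ell\geq1$, so we may set $u=0$, and only $(g,\ell)=(0,1)$ remains. It suffices to prove the claims for the resulting map $\mathsf v_0$.

If $\Gamma$ is a point, then $\mathsf v_0(\exp\sum_kt_k\tau_k)=\exp\sum_j\mathcal F_j(t)y_j$, and the claims are those of Lemma~\ref{lem:genus0}.

Let $\Gamma$ be a curve and let $\mathsf f\in A^1(E)$ be the fiber class. Divide $\mathsf A$ by the $\tau_k(\pt)$, and divide $\mathsf F$ by the parts $(m,h^a\mathsf f)$. This amounts to restricting to a fiber of $\mathbf P\to\Gamma$, so the induced map is given by the same formula with $\kappa=2$. Moreover, the linear term of $\mathsf v_0(\tau_j(\pt))$ is $(m,h^a\mathsf f)$ times the coefficient in Lemma~\ref{lem:genus0}(i). The change of variables which defines $\mathsf v_0$ therefore has a triangular and invertible linear part. So $\mathsf v_0$ is bijective, and the second claim follows from Lemma~\ref{lem:genus0}(ii).
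\end{proof}

We let $\mathsf w$ act on cycle-valued series by addition of $\Gamma$. That is, the series in class $\beta$ with insertion $\mathsf w\D$ is the image of the series in class $\beta-\Gamma$ with insertion $\D$ under $z\mapsto z+\Gamma$. Let $X'$ be the blow-up of $X$ along $\Gamma$, and let $\mathsf e$ be a line in a fiber of $E\to\Gamma$.

\begin{prop}\label{prop:Phi}
For each $k\geq0$ there are $l\geq1$, $\epsilon\in\{0,1\}$ and a homogeneous element $\Phi_k(\Gamma)\in\mathsf A$ with the following properties.
\begin{enumerate}
\item[(i)] $\Phi_k(\Gamma)$ is a non-zero multiple of $\tau_k(\Gamma)$, plus monomials in which $\tau_j(\Gamma)$ occurs only for $j<k$.
\item[(ii)] Let $\Omega$ be any product of descendents of subvarieties disjoint from $\Gamma$. After pushforward to $\Chow_\beta(X)$,
\begin{align*}
\PT^X_\beta\big(\Omega\,\Phi_k(\Gamma)\big)&=\PT^{X'}_{\beta-l\mathsf e}\big(\Omega\,\tau_0(\mathsf e)^\epsilon\big),\\
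\GW^X_\beta\big(\Omega\,\overline{\Phi_k(\Gamma)}\big)&=\GW^{X'}_{\beta-l\mathsf e}\big(\Omega\,\tau_0(\mathsf e)^\epsilon\big).
\end{align*}
\end{enumerate}
If $\Gamma$ is a curve, then $\epsilon=0$.
\end{prop}
\begin{proof}
Write $k=(\kappa-1)(l-1)+\epsilon$ with $0\leq\epsilon\leq\kappa-2$. We use the degenerations to the normal cone
\[ X\rightsquigarrow X'\cup_E\mathbf P,\qquad X'\rightsquigarrow X'\cup_E\p(N_{E/X'}\oplus\CO). \]
Both map to $X\times\mathbb A^1$, so their virtual classes push forward to $\Chow_\beta(X)\times\mathbb A^1$. The restrictions to $0$ and $1$ of a class on this product are rationally equivalent.

At $0$ we use the splitting of virtual cycles of \cite{Li,LW}. The diagonals of the powers and Hilbert schemes of $E$ have K\"unneth decompositions in Chow groups. The part of the cycle in $X$ which comes from the bubble is a multiple of $\Gamma$, or zero. So the bubble enters only through its numerical invariants. With the normalized series the formula has the same form in both theories \cite[Sec.~5.3]{Ob}.

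Thus, in each theory, there is a $\BK[\mathsf w]$-linear map $\mathsf{Rel}$ on $\mathsf F$, given by the classes of $(X',E)$ with insertion $\Omega$, with two properties. Inserting $\D$ on $X$, or $\overline\D$ on the GW side, gives $\mathsf{Rel}(\mathsf v(\D))$. The right side of (ii) equals $\mathsf{Rel}(\mathsf c)$, where $\mathsf c\in\mathsf F$ is the contribution of the second bubble. By \cite{PP2}, $\mathsf c$ is the same for both theories.

By a dimension count $\mathsf c$ has degree $(\kappa-1)l+\epsilon$. Work modulo $\mathsf w$. A curve in the second bubble then projects to $E$ in class $n\mathsf e$ with $n\geq0$, and its relative condition has size $l+n$. Such a condition has degree at least $(\kappa-1)(l+n)$, so $n=0$. The only monomial of size $l$ and the required degree is $y_1^\epsilon y_0^{l-\epsilon}$. Its coefficient is non-zero, because the lowest term in $u$ counts $l$ disjoint fibers. Put $\Phi_k(\Gamma)=\mathsf v^{-1}(\mathsf c)$. Then (ii) holds, and (i) follows from Lemma~\ref{lem:v} and homogeneity.
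\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Both series are multilinear in the classes $\gamma_j\in A^*(X)$. A zero-cycle on a smooth variety can be moved into any dense open set. A general deformation of a smooth free rational curve is smooth and free, and it avoids any given subset of codimension two \cite[II.3.7]{Ko}. Moving a zero-cycle on a smooth compactification of the parameter space shows that the curve is rationally equivalent to a combination of such deformations. So, for given orders $k_j$, we may always assume that the $\gamma_j$ are pairwise disjoint points and curves $\Gamma_j$.

Suppose first that all $\Gamma_j$ are points. Apply Proposition~\ref{prop:Phi} at each of them in turn. The series with insertion $\prod_j\Phi_{k_j}(\Gamma_j)$ become primary series of the blow-up, and these correspond by Corollary~\ref{cor:primary}. This insertion is a non-zero multiple of $\D$, plus monomials in which some $k_j$ have been replaced by finitely many smaller numbers. Such replacements generate a well-founded order on finite multisets. The theorem for zero-cycles, on all threefolds, follows by induction.

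In general, apply Proposition~\ref{prop:Phi} only along the curves $\Gamma_j$. The resulting series on the blow-up contain only descendents of points, so they correspond. We conclude by the same induction, now on the multiset of orders of the descendents of curves, for all $\beta$ at once. \qed

\section{Fano threefolds}\label{sec:fano}
\subsection{Proof of Theorem~\ref{thm:fano}(i)}
A Fano threefold is rationally connected. By Tian and Zong \cite{TZ}, $A_1(X)$ is therefore generated by rational curves. After enough very free teeth are attached, a rational curve becomes a limit of very free curves \cite[II.7.9, II.7.10]{Ko}. A general very free curve on a threefold is smooth \cite[II.3.14]{Ko}. Moving zero-cycles on the parameter spaces as above, we see that smooth free rational curves span $A_1(X)$. Now apply Theorem~\ref{thm:main}. \qed

\subsection{Proof of Theorem~\ref{thm:fano}(ii)}
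This part does not use Theorem~\ref{thm:pardon}. By Lemma~\ref{lem:nbhd}, every component of a cycle in $Z^\circ$ has positive Chern number. So $Z^-$ is empty. By Proposition~\ref{prop:dim}, the general cycle of each $\Sigma_j$ is a smooth, possibly disconnected, curve $C$ with multiplicity one. Let $g_j=1-\chi(\CO_C)$ and put
\[ N_{g,\beta}=\sum_{j:\,g_j=g}\sigma^![\Sigma_j]. \]
By \eqref{final} it remains to compute the multiplicities. By \eqref{kertheta}, the Hilbert scheme of smooth curves with Chow form $b$ is smooth at $C$. So it agrees there with an open set $\Sigma\subset\Sigma_j$. Let $\mathcal C\to\Sigma$ be the universal curve. Let $N$ be the normal bundle of $C$ in $Y$, which has degree $2g_j-2+d$.

\medskip\noindent\emph{Stable pairs.}
A pure sheaf with cycle $C$ is a line bundle on $C$. It is locally cyclic, so its flat deformations are line bundles on deformations of $C$. Over $\Sigma$, the space $M(Y)$ is therefore the relative symmetric power of $\mathcal C$ of order $k=n-1+g_j$. For $F=\CO_C(D)$ we have
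\[ \RHom(I,I)_0=-F-F^\vee+F^\vee\otimes F \]
in $K$-theory. On $\mathrm{Sym}^k(C)$, up to trivial bundles, $\BE^\vee$ is thus $H^0(\CO_D(D))-H^0(\det N|_D)$. The first term is the tangent bundle. So the multiplicity is
\[ \int_{\mathrm{Sym}^k(C)}c_k\big((\det N)^{[k]}\big)=\binom{\deg N}{k}, \]
as in \cite[Sec.~4.2]{PT}. Summing over $k$ gives $q^{1-g_j}(1+q)^{\deg N}$.

\medskip\noindent\emph{Stable maps.}
A stable map $f$ of genus $g_j+k$ with cycle $C$ satisfies $f_*\CO=\CO_C$. We claim that each infinitesimal deformation of $f$ factors through a unique deformation of $C$. Argue by induction over small extensions. The pullback of local equations of a deformation of $C$ is a section of $f_*f^*N=N$. There is a unique correction of the equations which makes it vanish, and by uniqueness the corrections glue. The two families have the same Chow form, since they agree off a finite set.

Over $\Sigma$, the stack $M(Y)$ is therefore the stack of degree one stable maps to $\mathcal C/\Sigma$. Up to classes pulled back from $\Sigma$, the two obstruction theories differ in $K$-theory by the vector bundle $\mathrm{Ob}$ of rank $2k$ with fibers $H^1(f^*N)/H^1(N)$. So the multiplicity is the integral of $c_{2k}(\mathrm{Ob})$ over the virtual class of degree one maps to $C$. These integrals were computed in \cite{Pan}; see also \cite[Sec.~8]{BP}. Their generating series, with weight $u^{2k}$, is $\big(\sin(u/2)/(u/2)\big)^{\deg N}$. This gives the second formula. \qed

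\begin{thebibliography}{99}
\bibitem{ACW} D. Abramovich, C. Cadman, J. Wise, \emph{Relative and orbifold Gromov-Witten invariants}, arXiv:1004.0981.
\bibitem{AJ} R. Anderson, D. Joyce, \emph{The Pandharipande-Thomas rationality conjecture for superpositive curve classes on projective complex 3-manifolds}, arXiv:2604.05664.
\bibitem{BF} K. Behrend, B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).
\bibitem{BP} J. Bryan, R. Pandharipande, \emph{The local Gromov-Witten theory of curves}, J. Amer. Math. Soc. 21 (2008).
\bibitem{CCIT} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, \emph{A mirror theorem for toric stacks}, Compos. Math. 151 (2015).
\bibitem{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{HHKQ} W. He, J. Hu, H.-Z. Ke, X. Qi, \emph{Blow-up formulae of high genus Gromov-Witten invariants in dimension six}, arXiv:1402.4221.
\bibitem{HLR} J. Hu, T.-J. Li, Y. Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).
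\bibitem{IP} E. Ionel, T. Parker, \emph{The Gopakumar-Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018).
\bibitem{Ke} H.-Z. Ke, \emph{Stable pair invariants under blow-ups}, arXiv:1407.6138.
\bibitem{KM} F. Knudsen, D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976).
\bibitem{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{Li} J. Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002).
\bibitem{LW} J. Li, B. Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. 23 (2015).
\bibitem{MNOP} D. Maulik, N. Nekrasov, A. Okounkov, R. Pandharipande, \emph{Gromov-Witten theory and Donaldson-Thomas theory I, II}, Compos. Math. 142 (2006).
\bibitem{MOOP} D. Maulik, A. Oblomkov, A. Okounkov, R. Pandharipande, \emph{Gromov-Witten/Donaldson-Thomas correspondence for toric 3-folds}, Invent. Math. 186 (2011).
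\bibitem{MR} D. Maulik, D. Ranganathan, \emph{The GW/PT conjectures for toric pairs}, arXiv:2603.07772.
\bibitem{MS} D. McDuff, K. Siegel, \emph{Counting curves with local tangency constraints}, J. Topol. 14 (2021).
\bibitem{Ob} G. Oberdieck, \emph{Marked relative invariants and GW/PT correspondences}, arXiv:2112.11949.
\bibitem{Pan} R. Pandharipande, \emph{Hodge integrals and degenerate contributions}, Comm. Math. Phys. 208 (1999).
\bibitem{PP1} R. Pandharipande, A. Pixton, \emph{Gromov-Witten/Pairs descendent correspondence for toric 3-folds}, Geom. Topol. 18 (2014).
\bibitem{PP2} R. Pandharipande, A. Pixton, \emph{Gromov-Witten/Pairs correspondence for the quintic 3-fold}, J. Amer. Math. Soc. 30 (2017).
\bibitem{PT} R. Pandharipande, R. Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).
\bibitem{Par} J. Pardon, \emph{Universally counting curves in Calabi-Yau threefolds}, arXiv:2308.02948, version of August 2025.
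\bibitem{STV} T. Sch\"urg, B. To\"en, G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
\bibitem{Si} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Vieweg, 2004.
\bibitem{TZ} Z. Tian, H. Zong, \emph{One-cycles on rationally connected varieties}, Compos. Math. 150 (2014).
\bibitem{Zi} A. Zinger, \emph{A comparison theorem for Gromov-Witten invariants in the symplectic category}, Adv. Math. 228 (2011).
\end{thebibliography}

\end{document}
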